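\documentclass[oneside,english]{amsart}
\usepackage{geometry,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Dir}{\mathcal E}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\gs}{\nabla_{\rm sp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{The threshold for rapid mixing in spherical spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gibbs measure of a spherical mixed $p$-spin model without external field satisfies a dimension-free log-Sobolev inequality if and only if the TAP equations have, in a quantitative sense, no solution other than zero. For the pure models this locates the transition in the worst-case mixing time of the Langevin dynamics. It is $O(\log N)$ at every temperature above the Barrat--Burioni--M\'ezard temperature and exponential in $N$ at every temperature below it. The proof has two parts. We show that a measure with small Fisher information has at least the free energy of some approximate TAP solution. We also show that the TAP formula for the free energy, which is accurate only up to $o(N)$, improves itself to a log-Sobolev inequality with an exponentially small error.
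\end{abstract}
\maketitle

\section{Introduction}

This paper is about the Langevin dynamics of the spherical mixed $p$-spin models. Their equilibrium is well understood. The free energy converges \cite{SubConv}, its limit is given by the Crisanti--Sommers formula \cite{CS,Tal,Chen}, and it can be recovered from the Thouless--Anderson--Palmer (TAP) free energy \cite{TAP,SubFE,SubTAP}. In physics the TAP free energy is expected to do more. Its local maxima should be the metastable states \cite{KPV}, so the dynamics should equilibrate quickly from every starting point exactly when there are no nontrivial TAP solutions. For the pure models the last such solutions disappear at the temperature studied by Barrat, Burioni and M\'ezard \cite{BBM}. Our goal is to prove that this is the threshold for rapid mixing, and to prove the corresponding criterion for every mixture.

Gheissari and Jagannath \cite{GJ} proved a dimension-free log-Sobolev inequality at sufficiently high temperature, by a curvature bound, and exponentially slow mixing at sufficiently low temperature. Further bounds on the spectral gap are in \cite{BJ18,Khu}. Ben Arous and Jagannath \cite{BJ24} showed that metastable states persist up to the Barrat--Burioni--M\'ezard temperature and raised the question of the exact boundary for slow mixing. Under the condition (P) below, Huang, Montanari and Pham \cite{HMP} gave a sampling algorithm, and Huang, Mohanty, Rajaraman and Wu \cite{HMRW} proved a weak Poincar\'e inequality with a stretched exponential error. These two results do not control exponentially rare starting points, and they remain valid at temperatures where worst-case mixing is slow. For the Sherrington--Kirkpatrick model with Ising spins see \cite{BB,EKZ} and, at the critical point, \cite{OAI}.

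We now define the model. For $u,v\in\R^N$ put $\ip uv=u\cdot v/N$ and $|u|=\ip uu^{1/2}$. We keep $\|\cdot\|$ for Euclidean and operator norms. Let $S_N=\{\sigma:|\sigma|=1\}$, with uniform measure $\mu_N$. Let $\xi(q)=\sum_{p\ge2}\gamma_p^2q^p$ have radius of convergence larger than $1$, and let
\[
H_N(\sigma)=\sum_{p\ge2}\gamma_pN^{-\frac{p-1}2}\sum_{i_1,\dots,i_p=1}^NJ_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p}
\]
with i.i.d.\ standard normal coefficients, so that $\E H_N(\sigma)H_N(\sigma')=N\xi(\ip\sigma{\sigma'})$. The inverse temperature is absorbed in $\xi$. The Gibbs measure is $dG\propto e^{H_N}d\mu_N$, and the Langevin dynamics has generator $\Delta_{\rm sp}+\gs H_N\cdot\gs$. With $\Dir(f)=\int\|\gs f\|^2dG$, its log-Sobolev constant and spectral gap are
\[
\alpha_N=\inf_f\frac{2\Dir(f)}{\Ent_G(f^2)}\ \le\ {\rm gap}_N=\inf_f\frac{\Dir(f)}{\Var_G(f)}.
\]
We write w.h.p.\ for ``with probability tending to one as $N\to\infty$''.

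For the pure model $\xi(q)=\beta^2q^p$ with $p\ge3$, the ratio $\max_{S_N}H_N/(\beta N)$ converges to an explicit constant $E_0>E_\infty:=2\sqrt{(p-1)/p}$, see \cite{ABC,SubCompl}. Define
\[
\beta_{\rm BBM}=\frac{p}{4(p-1)}\Big(\frac p{p-2}\Big)^{\frac{p-2}2}\Big(E_0-\sqrt{E_0^2-E_\infty^2}\Big).
\]
For example, $\beta_{\rm BBM}\approx0.894$ when $p=3$.

\begin{thm}\label{thm:pure}
Let $\xi(q)=\beta^2q^p$ with $p\ge3$ and $\beta\neq\beta_{\rm BBM}$. There is $c=c(p,\beta)>0$ such that:
\begin{enumerate}
\item if $\beta<\beta_{\rm BBM}$, then $\alpha_N\ge c$ w.h.p.;
\item if $\beta>\beta_{\rm BBM}$, then ${\rm gap}_N\le e^{-cN}$ w.h.p.
\end{enumerate}
\end{thm}

From any starting point, the law at time $1$ has relative entropy $O(N)$ with respect to $G$. So in the first case the worst-case mixing time in total variation is $O(\log N)$, while in the second it is exponential. The new part is (1). Part (2) follows the method of \cite{SubGibbs,BJ24}, and we include its short proof to cover all $p$ and $\beta$.

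Part (1) is a special case of a criterion for general mixtures. For $|m|<1$ the TAP free energy is
\[
\T(m)=H_N(m)+NV(|m|^2),\qquad V(q)=\tfrac12\big[\log(1-q)+\xi(1)-\xi(q)-(1-q)\xi'(q)\big].
\]
Its gradient is
\[
\nabla\T(m)=\nabla H_N(m)-\lambda(|m|^2)m,\qquad\lambda(q)=\frac1{1-q}+(1-q)\xi''(q).
\]
The origin always solves the TAP equations $\nabla\T(m)=0$. Set
\[
\kappa_N=\inf_{0<|m|<1}\frac{|\nabla\T(m)|}{|m|}.
\]

\begin{thm}\label{thm:mixed}
For every mixture $\xi$ as above and every $c>0$ there is $c'>0$ such that
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\P(\kappa_N\ge c,\ \alpha_N<c')=0,\qquad\lim_{N\to\infty}\P(\alpha_N\ge c,\ \kappa_N<c')=0.
\end{equation}
\end{thm}

We deduce this from three propositions. The first two assume Plefka's condition at all overlaps,
\begin{equation}\tag{P}
(1-q)^2\xi''(q)<1\quad\text{for all }q\in[0,1].
\end{equation}
For a probability measure $\nu$ on $S_N$ define its free energy and Fisher information by
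\[
\F(\nu)=\frac1N\Big(\int H_N\,d\nu-\KL(\nu|\mu_N)\Big),\qquad I(\nu)=\int\Big|\gs\log\frac{d\nu}{dG}\Big|^2d\nu.
\]
A small value of $I(\nu)$ means that $\nu$ is nearly stationary for the dynamics. The first proposition relates all such measures, which may depend on $H_N$ in any way, to TAP solutions.

\begin{prop}\label{prop:states}
Assume (P). For every $\eps>0$ there is $\eta>0$ such that w.h.p.\ every $\nu$ with $I(\nu)\le\eta$ satisfies
\[
\F(\nu)\ge\inf\big\{\T(m)/N:\ |\nabla\T(m)|\le\eps\big\}-\eps.
\]
\end{prop}

This will handle sets of exponentially small Gibbs measure. The second proposition handles all other sets.

\begin{prop}\label{prop:weak}
Assume (P). There are $K,c_1>0$ such that w.h.p., for all Lipschitz $f$,
\begin{equation}\label{eq:weak}
\Ent_G(f^2)\le K\Dir(f)+e^{-c_1N}\|f\|_\infty^2.
\end{equation}
\end{prop}

\begin{prop}\label{prop:conv}
If (P) fails, then $\kappa_N\to0$ and $\alpha_N\to0$ in probability. If (P) holds, then for every $c>0$ the second limit in \eqref{eq:main} holds for some $c'>0$.
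\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:mixed}]
By Proposition \ref{prop:conv} we may assume (P), and only the first limit is left. We work on the event $\kappa_N\ge c$. If $|\nabla\T(m)|\le\eps$, then $|m|\le\eps/c$, so $\T(m)/N\ge\xi(1)/2-C\eps$ for small $\eps$. By Markov's inequality for the partition function, w.h.p.\ $\KL(\nu|G)/N\le\xi(1)/2-\F(\nu)+o(1)$ for all $\nu$. Proposition \ref{prop:states} thus gives $\eta>0$ such that $\KL(\nu|G)\ge c_1N/4$ implies $I(\nu)\ge\eta$. For such $\nu$, the crude bound \eqref{eq:crude} below gives $\KL(\nu|G)\le CNI(\nu)$. Taking $d\nu\propto f^2dG$ we obtain
\begin{equation}\label{eq:small}
G(f\ne0)\le e^{-c_1N/4}\quad\Longrightarrow\quad\frac{c_1N}4\int f^2dG\le\Ent_G(f^2)\le C\Dir(f).
\end{equation}

Now let $f\ge0$ with $\int f^2dG=1$. Put $M=e^{c_1N/4}$, $f_1=f\wedge M$ and $f_2=(2f-M)_+$. By \eqref{eq:weak}, $\Ent_G(f_1^2)\le K\Dir(f)+o(1)$, and \eqref{eq:small} applies to $f_2$. Since $f\le f_2$ on $\{f>M\}$ and $\int f_2^2dG\le4$,
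\[
\Ent_G(f^2)\le\Ent_G(f_1^2)+\Ent_G(f_2^2)+C\le C\Dir(f)+C.
\]
This is a defective log-Sobolev inequality. Recall that $\Var(f)\le\Ent(f^2)$ for $f\ge0$. If in addition $G(f=0)\ge1/2$, then $\int f_1^2dG\le2\Var_G(f_1)$, and so
\[
1\le\int f_1^2dG+\int f_2^2dG\le C\Dir(f)+o(1).
\]
Applying this to the positive and negative parts of a function with median zero gives a Poincar\'e inequality. The constants in both inequalities do not depend on $N$, so $\alpha_N\ge c'$ by \cite[Proposition 5.1.3]{BGL}.
\end{proof}

Both Propositions \ref{prop:states} and \ref{prop:weak} are proved by backward induction on the strength of an external field, starting from a field so strong that convexity applies. The field comes from Eldan's stochastic localization \cite{Eldan,CE}, which was combined with the TAP equations in \cite{AMS,HMP}. There are two new steps. In Section \ref{sec:states} we show that the error in the TAP equations barely grows when the field is weakened, for every nearly stationary measure that satisfies some Poincar\'e inequality. In Section \ref{sec:weak} we show that \eqref{eq:weak} with any constant implies a covariance bound that does not depend on that constant. This keeps the step size of the induction fixed.

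Section \ref{sec:aux} collects auxiliary results. Propositions \ref{prop:states}, \ref{prop:weak} and \ref{prop:conv} are proved in Sections \ref{sec:states}, \ref{sec:weak} and \ref{sec:conv}, and Theorem \ref{thm:pure} in Section \ref{sec:pure}.

\section{Auxiliary results}\label{sec:aux}

Constants never depend on $N$. Terms $o(1)$ are bounded by deterministic sequences, uniformly in the points and measures under consideration, on events which hold w.h.p. We write $B(y,r)=\{z:|z-y|\le r\}$. For $y\in\R^N$ let
\[
\phi(y)=\log\int e^{H_N(\sigma)+y\cdot\sigma}d\mu_N(\sigma),\qquad\Phi(y)=\max_{|m|<1}\big(\T(m)+y\cdot m\big).
\]
We denote by $G_y$, $\F_y$, $I_y$ and $P_s^y$ the Gibbs measure, the two functionals and the Langevin semigroup of the Hamiltonian $H_N(\sigma)+y\cdot\sigma$. The barycenter of $\nu$ is $m(\nu)$.

\subsection{Derivatives of the Hamiltonian}

\begin{lem}\label{lem:der}
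For every $\omega>0$ there are $C,k$ such that w.h.p., uniformly in $|m|\le1$ and with $q=|m|^2$:
\begin{enumerate}
\item $\|\nabla^jH_N(m)\|\le CN^{1-j/2}$ for $0\le j\le4$, in the injective tensor norm;
\item the spectral measure of $\nabla^2H_N(m)$ is within Wasserstein distance $o(1)$ of the semicircle law of variance $\xi''(q)$;
\item at most $k$ eigenvalues of $\nabla^2H_N(m)$ exceed $2\sqrt{\xi''(q)}+\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is standard, see e.g.\ \cite{BSZ}. For the rest we argue as in \cite{SubFollow}. By (1) it is enough to consider a net of $e^{CN}$ points. At a fixed $m$, the restriction of $\nabla^2H_N(m)$ to $m^\perp$ is a scaled GOE matrix. Its spectral measure concentrates at speed $N^2$. Its $k$-th largest eigenvalue exceeds the edge by $\omega/2$ with probability at most $e^{-ckN}$ for large $N$, with $c$ independent of $k$ \cite[Appendix A]{ABC}. A union bound and interlacing finish the proof.
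\end{proof}

\subsection{The semigroup}

By Lemma \ref{lem:der}(1) and the log-Sobolev inequality for $\mu_N$, for all $y$ and $\nu$,
\begin{equation}\label{eq:crude}
\KL(\nu|G_y)\le CN\big(1+|y|^2+I_y(\nu)\big).
\end{equation}
Now let $|y|$ be bounded. Then the Bakry--\'Emery curvature is at least $-C$, which has the following standard consequences \cite{BGL,BoGL}. Below, $C(s)$ is increasing in $s$. The measure $\delta_\sigma P^y_s$ has Poincar\'e constant at most $C(s)$. Also $I_y(\nu P_s^y)\le C(s)I_y(\nu)$ and $\KL(\delta_\sigma P_1^y|G_y)\le CN$. Along the dynamics, $\F_y$ increases at rate $I_y$ and the barycenter moves at speed at most $\sqrt{I_y}$. Therefore
\begin{gather}
\F_y(\nu P^y_s)-\F_y(\nu)\le C(s)I_y(\nu),\qquad|m(\nu P^y_s)-m(\nu)|^2\le C(s)I_y(\nu),\label{eq:slow}\\
\int_1^\infty I_y(\delta_\sigma P_s^y)\,ds\le C\quad\text{for every }\sigma\in S_N.\label{eq:diss}
\end{gather}

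We also need that the map $(\sigma,y)\mapsto m(\delta_\sigma P_s^y)$ is smooth on the scale $\sqrt N$:
\begin{equation}\label{eq:flow}
\|\nabla_{\sigma,y}\,m(\delta_\sigma P_s^y)\|\le C(s),\qquad\|\nabla^2_{\sigma,y}\,m(\delta_\sigma P_s^y)\|\le C(s)/\sqrt N.
\end{equation}
To see this, write spherical Brownian motion as $O_s\sigma$, where $O_s$ is a Brownian motion on $SO(N)$. The Langevin dynamics can be realized as $O_sz_s$, where $z_0=\sigma$ and
\[
\dot z_s=O_s^{-1}U(O_sz_s,y),\qquad U(z,y)=({\rm Id}-zz^T/N)(\nabla H_N(z)+y).
\]
The first two derivatives of $U$ are bounded by $C$ and $C/\sqrt N$, and $O_s$ is an isometry. Gronwall's lemma gives the bounds in \eqref{eq:flow} for each path, and we take expectations.

\begin{lem}\label{lem:cap}
There is a constant $T\ge400$ such that w.h.p.\ the following holds whenever $T/2\le|y|\le3T$. The set $A_y=\{\sigma:\ip\sigma y<\frac34|y|\}$ has $G_y(A_y)\le e^{-N}$, and for all $f$,
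\[
\Ent_{G_y}(f^2)\le C\int\|\gs f\|^2dG_y+CN\int_{A_y}f^2dG_y+2e^{-N}\int f^2dG_y.
\]
\end{lem}

\begin{proof}
Since $|H_N|\le CN$, the first claim follows for large $T$ by comparing $A_y$ with the cap $\{\ip\sigma y\ge\frac78|y|\}$. On the geodesically convex cap $A'=\{\ip\sigma y\ge\frac12|y|\}$, the spherical Hessian of $H_N+y\cdot\sigma$ is at most $C-|y|/2\le-1$. So $G_y(\cdot\,|A')$ satisfies a log-Sobolev inequality by the Bakry--\'Emery criterion.

Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $A'$, $\chi_2$ supported in $A_y$, and gradients $O(N^{-1/2})$. Then $\Ent(f^2)\le\Ent(\chi_1^2f^2)+\Ent(\chi_2^2f^2)$. For the first term use the inequality on $A'$; removing the conditioning costs at most $-\log G_y(A')\int f^2dG_y$. For the second use \eqref{eq:crude}.
\end{proof}

We fix this $T$ for the rest of the paper.

\subsection{The free energy}

For a mixture $\zeta$, which may have a linear term, let $F(\zeta)$ be the limit of the free energy. By the Crisanti--Sommers formula \cite{Tal,Chen},
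\begin{equation}\label{eq:RS}
F(\zeta)\le\frac12\Big[\zeta(1)-\zeta(x)+\log(1-x)+\frac x{1-x}\Big]\quad\text{for all }x\in[0,1).
\end{equation}
Equality holds if $(1-q)^2\zeta''(q)\le1$ on $[0,1]$ and $\zeta'(x)=x/(1-x)^2$. Indeed, in that case $q\mapsto\zeta'(q)-\int_0^q(1-s\vee x)^{-2}ds$ is nonincreasing and vanishes at $x$, so $\delta_x$ satisfies the optimality criterion of \cite[Proposition 2.1]{Tal}.

We use the following result of Subag \cite{SubFE}, which combines his uniform concentration estimate with his computation of the TAP correction. Let
\[
\xi_q(x)=\xi(q+(1-q)x)-\xi(q)-(1-q)\xi'(q)x.
\]
Let ${\rm Band}(m,n,\rho)$ be the set of $(\sigma^1,\dots,\sigma^n)\in S_N^n$ such that $\ip{\sigma^i-m}m$ and $\ip{\sigma^i-m}{\sigma^j-m}$ lie in $[-\rho,\rho]$ for all $i\ne j$. For every $q\in[0,1)$ and $\eps>0$ there are $n\ge1/\eps$ and $\rho\in(0,\eps)$ such that w.h.p., for all $m$ with $|m|^2=q$,
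\begin{equation}\label{eq:Subag}
\Big|\frac1{nN}\log\int_{{\rm Band}(m,n,\rho)}e^{\sum_iH_N(\sigma^i)}d\mu_N^{\otimes n}-\frac{H_N(m)}N-\frac12\log(1-q)-F(\xi_q)\Big|\le\eps.
\end{equation}
Let $q_P$ be the largest root of $(1-q)^2\xi''(q)=1$ in $[0,1)$, and $q_P=0$ if there is none. By \eqref{eq:RS} with $x=0$,
\begin{equation}\label{eq:Ons}
\tfrac12\log(1-q)+F(\xi_q)\le V(q),\quad\text{with equality if }q\ge q_P.
\end{equation}

\begin{lem}\label{lem:TAP}
For every $\eps>0$ there is $K_\eps$ such that w.h.p.:
\begin{enumerate}
\item For every $\nu$ there is a partition of $S_N$ into at most $K_\eps$ sets $A_i$ such that, with $m_i=m(\nu(\cdot|A_i))$,
\[
\F(\nu)\le\sum_i\nu(A_i)\max\{\T(m_i)/N,-1/\eps\}+\eps.
\]
\item For every $m$ with $q_P\le|m|^2<1$ there is $\nu$ with $\|\int(\sigma-m)(\sigma-m)^Td\nu\|\le\eps N$ and $\F(\nu)\ge\T(m)/N-\eps$.
\item $G^{\otimes2}(\ip\sigma{\sigma'}\le\eps)\ge e^{-\eps N}$.
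\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose first that $\|\Cov(\nu)\|\le\delta N$ with $\delta$ small, and let $m=m(\nu)$. If $|m|$ is close to $1$, then half the mass of $\nu$ lies in a small cap and $\F(\nu)\le-1/\eps$. Otherwise, by compactness, $m$ is close to a point $\tilde m$ for which $|\tilde m|^2$ belongs to a fixed finite set, where we can take $|m-\tilde m|\le\rho/10$ for the corresponding $\rho$ in \eq ref{eq:Subag}. By Chebyshev's inequality, $\nu^{\otimes n}$ gives mass $1-O(\delta)$ to ${\rm Band}(\tilde m,n,\rho)$. Apply the Gibbs variational principle to $\nu^{\otimes n}$ on this set and on its complement. By \eqref{eq:Subag}, used with a smaller $\eps$, and \eqref{eq:Ons}, we get $\F(\nu)\le\T(m)/N+\eps/2$.

For general $\nu$, start from the trivial partition. In each round, split every cell whose conditional covariance has norm larger than $\delta N$, according to the sign of $v\cdot(\sigma-m_i)$, where $v$ is a top eigenvector. If these cells have total mass at least $\delta$, then $\sum_i\nu(A_i)|m_i|^2$ increases by at least $\delta^3/4$. So after at most $4/\delta^3$ rounds their mass is less than $\delta$. Conclude using $\F(\nu)\le\sum_i\nu(A_i)\F(\nu(\cdot|A_i))+o(1)$ and $\F\le C$.

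(2) Since $V$ is decreasing, we may replace $m$ by a nearby multiple and assume that $|m|^2$ lies in a fixed finite subset of $[q_P,1)$. Let $\nu$ be the one-replica marginal of $G^{\otimes n}$ conditioned on ${\rm Band}(m,n,\rho)$. The bound on $\F(\nu)$ follows from subadditivity of entropy, \eqref{eq:Subag} and \eqref{eq:Ons}. On the band, the Gram matrix of the vectors $\sigma^i-m$ shows that $\|\frac1n\sum_i(\sigma^i-m)(\sigma^i-m)^T\|\le(4/n+\rho)N$.

(3) Use \eqref{eq:Subag} at $q=0$, the convergence and concentration of the free energy, and
\[
G^{\otimes n}({\rm Band}(0,n,\rho))\le G^{\otimes2}(\ip\sigma{\sigma'}\le\rho)^{\lfloor n/2\rfloor}.\qedhere
\]
\end{proof}

Under (P) we have $q_P=0$. Since $\phi(y)=N\max_\nu\F_y(\nu)$, parts (1) and (2) then give
\begin{equation}\label{eq:phi}
\sup_{|y|\le R}|\phi(y)-\Phi(y)|=o(N)\quad\text{for every fixed }R,\qquad\phi(0)=N\xi(1)/2+o(N).
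\end{equation}
Upper bounds of this type were also obtained by Belius \cite{Belius}.

\subsection{The resolvent}

Assume (P). Then $\omega:=\frac12\inf_q(\lambda(q)-2\sqrt{\xi''(q)})$ is positive. For the semicircle law $\varrho$ of variance $\xi''(q)$,
\begin{equation}\label{eq:sc}
\int\frac{d\varrho(x)}{\lambda(q)-x}=1-q,\qquad\int\log(\lambda(q)-x)\,d\varrho(x)=\frac{(1-q)^2\xi''(q)}2-\log(1-q).
\end{equation}
Fix a smooth bounded function $\psi$ with bounded derivative such that $\psi(x)=1/x$ for $x\ge\omega$. Put
\[
M(m)=\lambda(|m|^2)-\nabla^2H_N(m),\qquad D(m)=\psi(M(m)).
\]
The matrix $-\nabla^2\T(m)$ differs from $M(m)$ by the rank one matrix $2\lambda'(|m|^2)mm^T/N$. Increments driven by a similar resolvent appear in \cite{JSS}. For a matrix $A$, let $\nabla^3\T(m)[A]$ be the vector with entries $\tr(A\,\partial_i\nabla^2\T(m))$.

\begin{lem}\label{lem:res}
Assume (P) and fix $b>0$. W.h.p., uniformly in $|m|^2\le1-b$, the matrix $D(m)\nabla^2\T(m)+{\rm Id}$ has bounded norm and rank at most $k+1$, and
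\[
N^{-1}\tr D(m)=1-|m|^2+o(1),\qquad\big|\nabla^3\T(m)[D(m)^2]+2m\big|=o(1).
\]
\end{lem}

\begin{proof}
The first two claims follow from Lemma \ref{lem:der} and \eqref{eq:sc}. Let $\Psi'=-\psi^2$ with $\Psi(x)=1/x$ for $x\ge\omega$. The same argument shows that
\[
u(m):=\tr\Psi(M(m))-N(1-|m|^2)=o(N)
\]
on a slightly larger ball. The first two derivatives of $M$ in a unit direction have operator norms $O(N^{-1/2})$ and $O(N^{-1})$, so $\|\nabla^2u\|\le C$. Taylor's formula now gives $|\nabla u|=o(1)$. Finally, $\partial_iu=-\tr(D^2\partial_iM)+2m_i$, and replacing $-M$ by $\nabla^2\T$ changes this vector by $O(N^{-1/2})$ in Euclidean norm.
\end{proof}

\section{Proof of Proposition \ref{prop:states}}\label{sec:states}

Put
\[
Z(y,m)=y+\nabla\T(m),\qquad\Lambda(y,m)=\T(m)/N+\ip ym.
\]
Choose $b>0$ so small that $|\nabla H_N(m)|+3T+2\le|m|/(2b)$ whenever $1-2b\le|m|^2\le1$. In this section we modify $V$ on $[1-b,1]$ so that it is smooth on $[0,1]$ and $-2V'\ge1/(2b)$ on $[1-2b,1]$. Then $\T$ satisfies the bounds of Lemma \ref{lem:der}(1). For $|y|\le3T$, both before and after the modification, $|Z(y,m)|\le1$ implies $|m|^2<1-2b$. So the modification does not affect the statement to be proved.

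We first show that a concentrated random vector cannot spread over many approximate TAP solutions.

\begin{lem}\label{lem:split}
There is $r_0>0$ such that the following holds w.h.p.\ for every fixed $r\le r_0$ and $L$. Let $|y|\le3T$, and let $X$ be a random vector in $B(0,1)$ whose law has Poincar\'e constant at most $L$. If $|Z(y,X)|\le\omega r/16$ with probability at least $1/2$, then $\E|X-z|^2\le4r^2+o(1)$ for some deterministic $z$ with $|z|^2<1-2b$.
\end{lem}

\begin{proof}
Let $\{z_i\}$ be a maximal $r$-separated subset of $\{z:|Z(y,z)|\le\omega r/16\}$. Fix $i$ and let $\Pi$ be the spectral projection of $\nabla^2\T(z_i)$ on $(-\omega,\infty)$. It has rank at most $k+1$. If $|z_j-z_i|\le4r$, then by Taylor's formula
\[
\omega|({\rm Id}-\Pi)(z_j-z_i)|\le|\nabla^2\T(z_i)(z_j-z_i)|\le\omega r/8+Cr^2\le\omega r/4.
\]
So the projections $\Pi z_j$ of these points are $r/2$-separated, and there are at most $\Delta=17^{k+1}$ of them.

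Let $0\le\chi_i\le1$ equal $1$ on $B(z_i,r)$, vanish outside $B(z_i,2r)$, and have $\|\nabla\chi_i\|\le2/(r\sqrt N)$. Every point is in the support of at most $\Delta$ of these functions. By the Poincar\'e inequality,
\[
\Delta\max_i\E\chi_i(X)\ge\sum_i(\E\chi_i(X))^2\ge\sum_i\E\chi_i(X)^2-\frac{4L\Delta}{r^2N}\ge\frac14.
\]
Hence some $B(z_i,2r)$ has probability at least $1/(4\Delta)$. Since $\Var|X-z_i|\le L/N$, the lemma follows.
\end{proof}

For a small constant $\theta\in(0,1]$, fixed below, define the defect
\[
\D(y,\nu)=|Z(y,m(\nu))|^2+\theta\big(\Lambda(y,m(\nu))-\F_y(\nu)\big)_+.
\]
Call the pair $(y,\nu)$ \emph{$(t,\eta,L)$-admissible} if $\nu$ has Poincar\'e constant at most $L$ and
\[
I_y(\nu)\le\eta,\qquad\int|y-t\sigma|^2d\nu(\sigma)\le2t.
\]
For $t\le T$ this forces $|y|\le2T$. Let ${\sf A}(t,e)$ be the following statement: there is $\eta>0$ such that, for every $L$, w.h.p.\ all $(t,\eta,L)$-admissible pairs have defect at most $e$. It is essential that $\eta$ does not depend on $L$.

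\begin{lem}\label{lem:step}
The statement ${\sf A}(T,e)$ holds for every $e>0$. There are constants $\theta,c_*,C_*>0$ such that for $e,h\in(0,c_*]$ and $0\le t\le T-h$,
\[
{\sf A}(t+h,e)\quad\Longrightarrow\quad{\sf A}\big(t,(1+C_*h)e+C_*h^{3/2}\big).
\]
\end{lem}

Take $h=T/n$ and start from ${\sf A}(T,\sqrt h)$. For large $n$ the lemma can be applied $n$ times, and it gives ${\sf A}(0,C\sqrt h)$. So ${\sf A}(0,e)$ holds for every $e>0$.

Given $\eps\in(0,1)$, choose $e$ so small that a defect at most $e$ implies $|Z|\le\eps$ and $\Lambda-\F\le\eps/3$, and let $\eta_0$ be as in ${\sf A}(0,e)$. Let $\nu$ be any measure and let $\sigma\sim\nu$. By \eqref{eq:diss}, for some $s\in[1,S+1]$ we have $\E I(\delta_\sigma P^0_s)\le C/S$. The pair $(0,\delta_\sigma P_s^0)$ is therefore $(0,\eta_0,C(S+1))$-admissible outside an event of probability $C/(S\eta_0)$. On that event $\F(\delta_\sigma P_s^0)\ge-C$. By \eqref{eq:slow} and the concavity of $\F$,
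\begin{align*}
\F(\nu)+C(S+1)I(\nu)&\ge\E\F(\delta_\sigma P_s^0)\\
&\ge\inf\{\T(m)/N:|\nabla\T(m)|\le\eps\}-\frac\eps3-\frac C{S\eta_0}.
\end{align*}
Choosing $S$ large and then $\eta$ small proves the proposition. We are left with the proof of Lemma \ref{lem:step}.

\subsection{Proof of Lemma \ref{lem:step}}

Let $(y,\nu)$ be $(T,\eta,L)$-admissible. By the Poincar\'e inequality, $|y-T\sigma|\le2\sqrt T$ with $\nu$-probability $1-o(1)$. Thus $|y|\ge T/2$ and $\nu(A_y)=o(1)$. Lemma \ref{lem:cap} gives $\KL(\nu|G_y)\le C\eta N+o(N)$, so by \eqref{eq:phi},
\[
\F_y(\nu)\ge\Phi(y)/N-C\eta-o(1).
\]
Apply Lemma \ref{lem:TAP}(1) with $\eps$ arbitrarily small. Since $\|\Cov(\nu)\|\le L$, we have $\sum_i\nu(A_i)|m_i-m(\nu)|^2\le K_\eps L/N$. Hence $m(\nu)$ is within distance $o(1)$ of a point which maximizes the unmodified $\Lambda(y,\cdot)$ up to $C\eta+o(1)$. Such points stay away from the boundary of the ball, so $|Z(y,m(\nu))|^2\le C\eta+o(1)$. Also $\Lambda(y,m(\nu))\le\Phi(y)/N$. This proves ${\sf A}(T,e)$.

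Now assume ${\sf A}(t+h,e)$, with threshold $\eta'$. Let $(y,\nu)$ be $(t,\eta,L)$-admissible, where $\eta$ is chosen below, and put $m=m(\nu)$. In the rest of the proof $H_N$ is fixed. The constants $C$ depend only on $\xi$, while the terms $o(1)$ may depend on all parameters.

\smallskip\noindent\emph{Step 1: a random admissible pair.}
Let $\sigma\sim\nu$ and let $g$ be an independent standard Gaussian vector. Define
\[
y'=y+h\sigma+\sqrt h\,g,\qquad\nu'=\delta_\sigma P_s^{y'},\qquad m'=m(\nu').
\]
On the exponentially unlikely event $|y'|>3T$ we use the radial projection of $y'$ onto $B(0,3T)$ in the definition of $\nu'$. By \eqref{eq:crude}, this event contributes at most $C\eta+o(1)$ to the expectations below, and we do not mention it again.

By \eqref{eq:diss} we can choose $S=S(\eta',h)$ and a deterministic $s\in[1,S+1]$ so that $I_{y'}(\nu')\le\eta'$ with probability at least $1-h^2$. By \eqref{eq:flow}, $m'$ is a $C(S+1)$-Lipschitz function of $(\sigma,y')$. So the law of $(\sigma,g,m')$ has a Poincar\'e constant bounded independently of $N$. In particular, the norm $|\cdot|$ of any Lipschitz function of these vectors has variance $O(1/N)$.

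Let $\nu_{y'}$ be the conditional law of $\sigma$ given $y'$. Its density with respect to $G_{y'}$ is proportional to $d\nu/dG_y$. Therefore $\E I_{y'}(\nu_{y'})=I_y(\nu)\le\eta$. Also $\E[\nu'|y']=\nu_{y'}P^{y'}_s$. By \eqref{eq:slow} and the concavity of $\F_{y'}$, we can choose $\eta$, depending on $S$ and $h$ but not on $L$, so that
\begin{equation}\label{eq:stat}
\E\big|\E[m'-\sigma\,|\,y']\big|^2\le h^4,\qquad\E\F_{y'}(\nu')\le\E\F_{y'}(\nu_{y'})+h^2.
\end{equation}

The variable
\[
\int|y'-(t+h)\sigma'|^2d\nu'(\sigma')=|y'-(t+h)m'|^2+(t+h)^2(1-|m'|^2)
\]
concentrates. By \eqref{eq:stat} its mean is at most $\E|y'-(t+h)\sigma|^2+Ch^2\le2t+h+Ch^2$. So $(y',\nu')$ is $(t+h,\eta',C(S+1))$-admissible with probability at least $1-2h^2$. On the complementary event the defect is bounded by $C$. Hence
\begin{equation}\label{eq:ED}
\E\D(y',\nu')\le e+Ch^2.
\end{equation}

\smallskip\noindent\emph{Step 2: the fluctuations of $m'$.}
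Set
\[
\bar m=\E m',\quad d=m'-\bar m,\quad a^2=\E|d|^2,\quad Z'=Z(y',m'),\quad v^2=\E|Z'-\E Z'|^2.
\]
By \eqref{eq:stat}, $|\bar m-m|\le h^2$. By \eqref{eq:ED}, $\E|Z(y,m')|^2\le C(e+h)$. Fix a small constant $r$. If $c_*$ is small enough, then Lemma \ref{lem:split} applies to $m'$. It gives $a\le3r$ and $|\bar m|^2\le1-b$. Note also that $\E|d|^j=a^j+o(1)$ for $j\le4$.

Write $A=\nabla^2\T(\bar m)$ and $D=D(\bar m)$. By Taylor's formula,
\begin{equation}\label{eq:Taylor}
Z'=Z(y,\bar m)+h\sigma+\sqrt h\,g+Ad+\tfrac12\nabla^3\T(\bar m)[dd^T]+O(|d|^3).
\end{equation}
Thus $Z'-\E Z'=\sqrt h\,g+Ad$, up to an error of mean square at most $C(h+a^2)^2+o(1)$. Multiply this by $D$. The vectors $d$ and $g$ have bounded covariance, so a matrix of bounded rank and norm maps them to vectors of mean square $o(1)$. By Lemma \ref{lem:res},
\[
d=\sqrt h\,Dg+w,\qquad(\E|w|^2)^{1/2}\le C(v+h+a^2).
\]
In particular $a\le C(\sqrt h+v+a^2)$. If $r$ is small enough we can absorb the last term, and since $v$ is small we obtain
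\begin{equation}\label{eq:w}
a^2\le C(h+v^2),\qquad\E|w|^2\le C(h^2+v^2).
\end{equation}

\smallskip\noindent\emph{Step 3: the TAP equations.}
By \eqref{eq:w}, Lemma \ref{lem:der}(1) and Lemma \ref{lem:res},
\begin{align*}
\tfrac12\E\nabla^3\T(\bar m)[dd^T]&=\tfrac h2\nabla^3\T(\bar m)[D^2]+O(\sqrt h\,v+v^2+h^{3/2})\\
&=-h\bar m+O(\sqrt h\,v+v^2+h^{3/2}).
\end{align*}
When we take expectations in \eqref{eq:Taylor}, the term $-h\bar m$ cancels $h\E\sigma=hm$ up to $O(h^3)$. Therefore
\[
|Z(y,m)|\le|\E Z'|+C(\sqrt h\,v+v^2+h^{3/2}).
\]
We square this and use $2C|\E Z'|\sqrt h\,v\le v^2/4+4C^2h|\E Z'|^2$. The other terms containing $v$ add up to at most $v^2/4+Ch^2$ if $c_*$ is small. Since $|\E Z'|^2=\E|Z'|^2-v^2$, we get
\begin{equation}\label{eq:Zstep}
|Z(y,m)|^2\le(1+Ch)\E|Z'|^2-\tfrac12v^2+Ch^2.
\end{equation}

\smallskip\noindent\emph{Step 4: the free energy.}
Expanding $\Lambda(y',m')$ around $\bar m$ gives
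\[
\E\Lambda(y',m')=\Lambda(y,m)+h|m|^2+\E\big[\sqrt h\ip gd+\tfrac12\ip d{Ad}\big]+O(ha+a^3+h^2).
\]
Substitute $d=\sqrt h\,Dg+w$. The terms linear in $w$ cancel up to $o(1)$, because $ADg=-g+o(1)$ in mean square. By Lemma \ref{lem:res} and \eqref{eq:w},
\[
\E\Lambda(y',m')=\Lambda(y,m)+\tfrac h2(1+|m|^2)+O(v^2+h^{3/2}).
\]

Let $J$ be the mutual information of $\sigma$ and $y'$. The chain rule for relative entropy gives $\F_y(\nu)=\E\F_{y'}(\nu_{y'})-h+J/N$. By the I-MMSE identity \cite{GSV} and the monotonicity of the mean square error, followed by \eqref{eq:stat},
\[
\frac JN\ge\frac h2\big(1-\E|\E[\sigma|y']|^2\big)\ge\frac h2(1-|m|^2-a^2)-Ch^2.
\]
Combining the last three formulas with \eqref{eq:stat}, we find a constant $C_1\ge1$, independent of $\theta$, such that
\begin{equation}\label{eq:Fstep}
\Lambda(y,m)-\F_y(\nu)\le\E\big[\Lambda(y',m')-\F_{y'}(\nu')\big]+C_1(v^2+h^{3/2}).
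\end{equation}

Take $\theta=1/(2C_1)$. Then the terms $v^2$ in \eqref{eq:Zstep} and \eqref{eq:Fstep} cancel in the defect, and
\[
\D(y,\nu)\le(1+Ch)\E\D(y',\nu')+Ch^{3/2}.
\]
Together with \eqref{eq:ED} this proves the lemma.\qed

\section{Proof of Proposition \ref{prop:weak}}\label{sec:weak}

Let $\pi_t$ be the law of $t\sigma+\sqrt t\,g$, where $\sigma\sim G$. If $\gamma_t$ is the density of $\sqrt t\,g$, then
\begin{equation}\label{eq:pi}
d\pi_t(y)=e^{\phi(y)-\phi(0)-tN/2}\gamma_t(y)\,dy.
\end{equation}
The following lemma, proved at the end of the section, is our input on the scale of the free energy.

\begin{lem}\label{lem:macro}
Assume (P). There are $K_0\ge1$ and $r\in(0,1)$ such that for every $t\in(0,T]$ there is $c>0$ with the following property. W.h.p., for all $y$ outside a set of $\pi_t$-measure $e^{-cN}$, and all $z\in B(y,r)$,
\begin{equation}\label{eq:macro}
\phi(z+w)\le\phi(z)+\nabla\phi(z)\cdot w+\tfrac12K_0\|w\|^2+o(N)\quad\text{for all }w\in\R^N.
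\end{equation}
\end{lem}

Say that $y$ is \emph{$(K,c)$-good} if $G_y$ satisfies \eqref{eq:weak} with constants $K$ and $c$. The next lemma removes the error term from \eqref{eq:macro}. The constant in its conclusion does not depend on $K$.

\begin{lem}\label{lem:micro}
Fix $K,c>0$ and $\rho\in(0,1)$. W.h.p.\ the following holds for all $|z|\le3T$. If $z$ satisfies \eqref{eq:macro} and all points of $B(z,\rho)$ are $(K,c)$-good, then
\begin{equation}\label{eq:micro}
\phi(z+w)\le\phi(z)+\nabla\phi(z)\cdot w+K_0\|w\|^2\quad\text{for all }w\in\R^N.
\end{equation}
\end{lem}

\begin{proof}
Let $y\in B(z,\rho)$. Applying \eqref{eq:weak} to $f+\|f\|_\infty$ gives
\begin{equation}\label{eq:WPI}
\Var_{G_y}(f)\le K\int\|\gs f\|^2dG_y+4e^{-cN}\|f\|_\infty^2.
\end{equation}
Let $\|v\|=1$ and $\ell(\sigma)=v\cdot\sigma$, so that $\partial_v^2\phi(y)=\Var_{G_y}(\ell)\le K+o(1)$. By \eqref{eq:WPI} and Gronwall's lemma, $\Var_{G_y}(P_S^y\ell)\le Ke^{-2S/K}+o(1)$. Integration by parts gives
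\[
\partial_v^2\phi(y)=\Cov_{G_y}(\ell,P_S^y\ell)+\int u(\sigma,y)\,dG_y(\sigma),\qquad u(\sigma,y)=\int_0^S\gs\ell\cdot\gs P_s^y\ell\,ds.
\]
Choose $S=S(K)$ so that the first term is at most $1/8$ in absolute value.

By \eqref{eq:flow}, $u$ is bounded by $C(S)$ and is $C(S)/\sqrt N$-Lipschitz in $(\sigma,y)$. The derivative of the second term with respect to $y$, in the direction $v$, equals $\int\partial_vu\,dG_y+\Cov_{G_y}(u,\ell)$. By \eqref{eq:WPI} this is $O(N^{-1/2})$. So there is $\rho'>0$, independent of $N$ and $v$, such that $\partial_v^2\phi$ varies by at most $1/2$ on the segment from $z$ to $z+\rho'\sqrt Nv$.

By \eqref{eq:macro} with $w=\rho'\sqrt Nv$, a weighted average of $\partial_v^2\phi$ over this segment is at most $K_0+o(1)$. Hence $\partial_v^2\phi\le2K_0$ on all of it. This proves \eqref{eq:micro} for $|w|\le\rho'$. For $|w|>\rho'$ the error in \eqref{eq:macro} is smaller than $K_0\|w\|^2/2$.
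\end{proof}

Fix $h=T/n\le1/(4K_0)$. We prove the following by backward induction on $j=n,\dots,0$. There are $K_j,c_j>0$ and $r_j\in(0,1)$ such that w.h.p., for $y$ outside a set of $\pi_{jh}$-measure $e^{-c_jN}$, all points of $B(y,r_j)$ are $(K_j,c_j)$-good. Since $\pi_0=\delta_0$, the case $j=0$ is the proposition. The case $j=n$ follows from Lemma \ref{lem:cap}. The inductive step is a two-scale argument in the spirit of \cite{GOVW,BB,CE}.

Assume the claim for $j+1$. By Lemmas \ref{lem:macro} and \ref{lem:micro}, there are $\rho,c>0$ and a closed set $E$ with $\pi_{(j+1)h}(E^c)\le e^{-cN}$ such that every point of $E^+=E+B(0,\rho)$ is $(K_{j+1},c_{j+1})$-good and satisfies \eqref{eq:micro}.

Let $Q_z$ be the law of $y'=z+h\sigma+\sqrt h\,g$, where $\sigma\sim G_z$. Then
\[
dQ_z(y')=e^{\phi(y')-\phi(z)-hN/2}\gamma_h(y'-z)\,dy',\qquad G_z=\int G_{y'}\,dQ_z(y'),
\]
and $\pi_{(j+1)h}=\int Q_y\,d\pi_{jh}(y)$. By Markov's inequality, $Q_y(E^c)\le e^{-cN/2}$ for $y$ outside a set of $\pi_{jh}$-measure $e^{-cN/2}$. Fix such a $y$ and let $z\in B(y,r_j)$. On $B(z,3)$, whose complement has $Q_z$-measure at most $e^{-N/2}$, we have $dQ_z/dQ_y\le e^{Cr_jN/h}$. So if $r_j$ is small enough, then $Q_z(E^c)\le e^{-c'N}$ for some $c'>0$.

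We compare $Q_z$ with a log-concave measure. Define
\[
\tilde\phi(y')=\inf_{x\in E^+}\big[\phi(x)+\nabla\phi(x)\cdot(y'-x)+K_0\|y'-x\|^2\big],\qquad d\tilde Q=e^{\tilde\phi-\phi}\,dQ_z.
\]
By \eqref{eq:micro}, $\tilde Q\ge Q_z$, and the two measures coincide on $E^+$. The function $\tilde\phi-K_0\|\cdot\|^2$ is concave, so $\tilde Q$ is a finite measure which is strongly log-concave with parameter $1/h-2K_0\ge1/(2h)$. Apply its Poincar\'e inequality to the function $1\wedge\inf_{x\in E}|y'-x|/\rho$. This gives
\[
\tfrac14\min\big\{\tilde Q(E),\tilde Q((E^+)^c)\big\}\le\frac{2h}{\rho^2N}Q_z(E^+\setminus E).
\]
Since $\tilde Q(E)\ge1/2$, we conclude that $\tilde Q(E^c)\le2e^{-c'N}$.

Let $f$ be a nonzero Lipschitz function and put $\bar f(y')=\int f^2dG_{y'}$. We have
\[
\Ent_{G_z}(f^2)=\int\Ent_{G_{y'}}(f^2)\,dQ_z+\Ent_{Q_z}(\bar f).
\]
By the log-Sobolev inequality for $\tilde Q$,
\[
\Ent_{Q_z}(\bar f)\le\inf_{a>0}\int\Big(\bar f\log\frac{\bar f}a-\bar f+a\Big)d\tilde Q\le h\int\frac{\|\nabla\bar f\|^2}{\bar f}\,d\tilde Q.
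\]
The vector $\nabla\bar f/\bar f$ is the difference of the barycenters of $f^2G_{y'}/\bar f$ and $G_{y'}$. For $y'\in E$, the bound \eqref{eq:micro} and the variational formula for entropy give $\|\nabla\bar f\|^2/\bar f\le4K_0\Ent_{G_{y'}}(f^2)$. For all $y'$ we have $\|\nabla\bar f\|^2/\bar f\le4N\|f\|_\infty^2$ and $\Ent_{G_{y'}}(f^2)\le\|f\|_\infty^2$. As $4K_0h\le1$,
\begin{align*}
\Ent_{G_z}(f^2)&\le2\int_E\Ent_{G_{y'}}(f^2)\,dQ_z+CNe^{-c'N}\|f\|^2_\infty\\
&\le2K_{j+1}\int\|\gs f\|^2dG_z+e^{-c_jN}\|f\|_\infty^2
\end{align*}
for some $c_j>0$. This completes the induction.

\subsection{Proof of Lemma \ref{lem:macro}}

Steps 1 and 2 below are close to the analysis of the planted model in \cite{HMP}. We give the argument because we need exponential bounds. Let $\zeta(q)=\xi(q)+tq$. By (P), the equation $\zeta'(q)=q/(1-q)$ has a unique root $q_t\in[0,1)$. It is continuous and increasing in $t\in[0,T]$.

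\smallskip\noindent\emph{Step 1: the location of the maximizers.}
Consider the planted model. Here $\sigma^0\sim\mu_N$, the Hamiltonian is a copy of $H_N$ plus $N\xi(\ip{\sigma^0}\cdot)$, and $y=t\sigma^0+\sqrt t\,g$. The law of this Hamiltonian has density $e^{\phi(0)-N\xi(1)/2}$ with respect to the original one. Given the Hamiltonian, $y\sim\pi_t$, and given both, $\sigma^0\sim G_y$.

On the section $\{\ip\sigma{\sigma^0}=s\}$, the total Hamiltonian is $N\zeta(s)$, plus a centered Gaussian constant, plus a spherical model with mixture $x\mapsto\zeta(s^2+(1-s^2)x)-\zeta(s^2)$. This mixture inherits (P). The volume of the section contributes $\frac12\log(1-s^2)$. Apply \eqref{eq:RS} with $s^2+(1-s^2)x=|s|$. It shows that the limiting free energy of the section is at most
\[
\zeta(s)-\zeta(|s|)+\tfrac12\big[\zeta(1)+\zeta(|s|)+|s|+\log(1-|s|)\big],
\]
with equality at $s=q_t$. For every $t\in[0,T]$ this function of $s$ has its unique maximum at $q_t$. We pass from sections to thin bands by the Lipschitz bound on the Hamiltonian, and use Gaussian concentration. It follows that the planted expectation of $G_y(|\ip\sigma{\sigma^0}-q_t|>\delta)$ is at most $e^{-4cN}$ for large $N$. By compactness, $c=c(\delta)\in(0,1)$ can be chosen independently of $t$.

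Return to the original model. By \eqref{eq:phi} and Markov's inequality, w.h.p., for $y$ outside a set of $\pi_t$-measure $e^{-cN}$, we have $|y|\le2T$ and
\[
G_y^{\otimes2}(|\ip\sigma{\sigma'}-q_t|>\delta)\le e^{-cN}.
\]
For $z\in B(y,c/8)$ we have $dG_z/dG_y\le e^{cN/4}$. So for any $z,z'$ in this ball, $\ip{\nabla\phi(z)}{\nabla\phi(z')}$ is within $\delta+o(1)$ of $q_t$. Hence $|\nabla\phi(z)-\nabla\phi(y)|\le2\sqrt\delta+o(1)$.

Let $z\in B(y,c/16)$ and let $m$ be any maximizer in the definition of $\Phi(z)$. Then $\Phi(z+w)\ge\Phi(z)+w\cdot m$. Take $w$ in the direction of $m-\nabla\phi(y)$, with $|w|=c/16$, and use \eqref{eq:phi}. We obtain
\begin{equation}\label{eq:loc}
|m-\nabla\phi(y)|\le3\sqrt\delta,\qquad\big||m|^2-q_t\big|\le8\sqrt\delta.
\end{equation}

\smallskip\noindent\emph{Step 2: the Hessian.}
We claim that there is $c_0>0$, independent of $t$, such that w.h.p.\ the following holds for $y$ outside a set of exponentially small $\pi_t$-measure: every maximizer for $\Phi(y)$ has $\nabla^2\T(m)\le-2c_0$.

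Call $m$ bad if this inequality fails. By \eqref{eq:loc} we need only consider $q=|m|^2$ in an arbitrarily small fixed interval around $q_t>0$. Write $\chi=1-q$ and $u=\chi^2\xi''$, where $\lambda$ and the derivatives of $\xi$ are evaluated at $q$. A maximizer satisfies $y=y(m):=-\nabla\T(m)$. By Lemma \ref{lem:der} and \eqref{eq:sc}, $|\det\nabla^2\T(m)|\le e^{N(u/2-\log\chi)+o(N)}$. We combine this with \eqref{eq:pi}, \eqref{eq:phi} and the area formula. The $\pi_t$-measure of the fields which have a bad maximizer in our shell is at most $e^{o(N)}X$, where
\[
X=\int\mathbf 1\{m\text{ bad}\}\,e^{\T(m)+y(m)\cdot m+\frac N2(u-2\log\chi-\xi(1)-t)}\gamma_t(y(m))\,dm
\]
and the integral is over the shell. It suffices to show that $\E X$ is exponentially small.

Note that $e^{y\cdot m}\gamma_t(y)=e^{Ntq/2}\gamma_t(y-tm)$. The factor $e^{H_N(m)}$ contributes $e^{N\xi(q)/2}$ and turns $H_N$ into $\tilde H+N\xi(\ip m\cdot)$, where $\tilde H$ is a copy of $H_N$. Let $a=t+\xi'$. The vector $Y=\nabla\tilde H(m)+\sqrt t\,g$ is Gaussian with covariance $a\,{\rm Id}+\xi''mm^T/N$, and we denote its density by $p_Y$. The expectation of the integrand equals
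\[
e^{\frac N2(u-\log\chi-\chi a)}\;p_Y((\lambda-a)m)\;\P\big(m\text{ bad}\,\big|\,Y=(\lambda-a)m\big).
\]

At $q=q_t$ we have $a=q/\chi$ and $\lambda-a=1+\chi\xi''$. The exponential rates of the first factor, the density and the volume of the sphere $\{|m|^2=q\}$ are then one half of
\[
u-\log\chi-q,\qquad-\log(2\pi a)-\chi-u,\qquad\log(2\pi eq),
\]
respectively. Their sum is zero, and it is continuous in $q$. So we only need to show that the conditional probability is exponentially small, uniformly for $q$ near $q_t$.

Decompose $\R^N=m^\perp\oplus\R m$ and write
\[
\nabla^2\T(m)=\begin{pmatrix}W-\lambda&b\\b^T&d\end{pmatrix}.
\]
Here $W$ is a GOE matrix with off-diagonal variance $\xi''/N$, independent of $(Y,b)$. Before conditioning, an entry of $b$ has variance $(\xi''+q\xi''')/N$, and its covariance with the corresponding entry of $Y$ is $\sqrt{q/N}\,\xi''$. The second radial derivative of $\tilde H$ has covariance $\sqrt{q/N}(2\xi''+q\xi''')$ with the radial entry of $Y$. Thus, conditionally, $b$ is a centered isotropic Gaussian vector and $d$ is Gaussian with variance $O(1/N)$. At $q=q_t$,
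\[
\E\|b\|^2\to\xi''+q\xi'''-\chi(\xi'')^2,\qquad\E d=\chi(2\xi''+q\xi''')+q\xi''-\lambda-2q\lambda'.
\]
Outside an event of exponentially small probability, $W-\lambda\le-\omega$, the norm of $b$ is bounded, and by \eqref{eq:sc} the Schur complement $d+b^T(\lambda-W)^{-1}b$ is as close as we wish to
\[
\E d+\chi\big(\xi''+q\xi'''-\chi(\xi'')^2\big)=-\frac{(1-u)(1+q-u)}{\chi^2}.
\]
In the last equality we used $\lambda'=\chi^{-2}-\xi''+\chi\xi'''$. By (P), the right-hand side is negative and bounded away from zero, uniformly in $t\in[0,T]$. This gives $\nabla^2\T(m)\le-2c_0$ with $c_0$ independent of $t$. The conditional parameters are continuous in $q$, so the claim follows.

\smallskip\noindent\emph{Step 3: conclusion.}
Use \eqref{eq:loc} once more, now with a small $\delta$ depending only on $c_0$ and $\xi$, and put $r=c(\delta)/32$. By Step 2 and Lemma \ref{lem:der}(1), $\nabla^2\T\le-c_0$ on the ball $B(\nabla\phi(y),3\sqrt\delta)$. This ball contains the maximizers for all $z\in B(y,2r)$. So $\nabla\Phi$ is $1/c_0$-Lipschitz on $B(y,2r)$. Since $\phi$ is convex, \eqref{eq:phi} implies that $|\nabla\phi-\nabla\Phi|=o(1)$ on $B(y,r)$. This proves \eqref{eq:macro} for $|w|\le r$, provided $K_0\ge1/c_0$. For $|w|>r$ we use $|\nabla\phi|\le1$ and take $K_0\ge4/r$.\qed

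\section{Proof of Proposition \ref{prop:conv}}\label{sec:conv}

Fix $c>0$. We first show that on the event $\alpha_N\ge c$, w.h.p.,
\begin{equation}\label{eq:PL}
|m|\le C|\nabla\T(m)|+o(1)\quad\text{whenever }q_P\le|m|^2<1,
\end{equation}
where $C=C(c,\xi)$. This is clear when $|m|$ is near $1$, so assume that $|m|^2\le1-b$ for a constant $b>0$.

Under $G^{\otimes2}$ the overlap concentrates around $|m(G)|^2$ at exponential speed, by the log-Sobolev inequality. Lemma \ref{lem:TAP}(3) then gives $|m(G)|=o(1)$.

Fix a small $d>0$, and put $\eps=d^2$ and $\eps'=d^2/K_\eps$. Let $\nu$ be the measure of Lemma \ref{lem:TAP}(2) with accuracy $\eps'$. Set $\nu_s=\nu P^0_s$ and $k(s)=(\KL(\nu_s|G)/N)^{1/2}$. By the argument of Otto and Villani \cite{OV},
\[
N^{-1/2}W_2(\nu,\nu_s)\le\sqrt{2/c}\,(k(0)-k(s)).
\]
Letting $s\to\infty$ gives $|m|\le Ck(0)+d+o(1)$.

If $k(0)>d$, choose $s$ with $k(s)=k(0)-d$. Then
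\[
\F(\nu_s)=\F(\nu)+k(0)^2-k(s)^2\ge\T(m)/N-d^2+dk(0).
\]
Let $A_i$ and $m_i$ be given by Lemma \ref{lem:TAP}(1) for $\nu_s$. Couple $\sigma_s\sim\nu_s$ and $\sigma_0\sim\nu$ optimally. By the choice of $\nu$, for each $i$ we have $\nu_s(A_i)\,|\E[\sigma_0-m\,|\,\sigma_s\in A_i]|^2\le\eps'$. Therefore
\[
\sum_i\nu_s(A_i)|m_i-m|^2\le4d^2/c+2K_\eps\eps'\le Cd^2.
\]
The function $\T/N$ is bounded above and smooth near $m$. So for small $\eps$,
\[
\max\{\T(m_i)/N,-1/\eps\}\le\T(m)/N+|\nabla\T(m)||m_i-m|+C|m_i-m|^2.
\]
Hence $\F(\nu_s)\le\T(m)/N+Cd|\nabla\T(m)|+Cd^2$. Comparing the two bounds on $\F(\nu_s)$ gives $k(0)\le C|\nabla\T(m)|+Cd$, which also holds when $k(0)\le d$. Since $d$ is arbitrary, \eqref{eq:PL} follows.

Suppose that (P) holds. As $\nabla^2H_N(0)$ is a scaled GOE matrix, w.h.p.\ $\nabla^2\T(0)\le-\omega$. So $|\nabla\T(m)|\ge\omega|m|/2$ on a ball of constant radius around the origin. Outside this ball we use \eqref{eq:PL}. This proves the second claim of the proposition.

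Suppose that (P) fails. Then $(1-q_P)^2\xi''(q_P)=1$, and so $\lambda(q_P)=2\sqrt{\xi''(q_P)}$. If $q_P>0$, let $m$ maximize $\T$ on $\{q_P\le|m|^2<1\}$. Either $m$ is a critical point of $\T$, or $|m|^2=q_P$ and $\nabla H_N(m)=xm$ for some $x\le\lambda(q_P)$. In the second case $\nabla^2H_N(m)\le x$ on $m^\perp$, so $x\ge\lambda(q_P)-o(1)$ by Lemma \ref{lem:der}(2). In both cases $|\nabla\T(m)|=o(1)$.

If $q_P=0$, let $m$ be a top eigenvector of $\nabla^2H_N(0)$ with $|m|=\delta$, where $\delta$ is a small constant. Then $|\nabla\T(m)|\le C\delta^2+o(1)$.

Either way $\kappa_N\to0$ in probability. These points also violate \eqref{eq:PL}, so $\P(\alpha_N\ge c)\to0$ for every $c>0$.\qed

\section{Proof of Theorem \ref{thm:pure}}\label{sec:pure}

Let $z(q)=\beta(1-q)q^{p/2-1}$. It increases on $[0,\frac{p-2}p]$ and decreases afterwards. The polynomial $P(z)=p(p-1)z^2-pE_0z+1$ has the roots
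\[
z_\pm=\frac{E_0\pm\sqrt{E_0^2-E_\infty^2}}{2(p-1)},
\]
and $\beta_{\rm BBM}$ is exactly the value of $\beta$ at which $\max_qz(q)=z_-$.

Let $\beta<\beta_{\rm BBM}$, so that $P(z(q))$ is bounded below by a positive constant. By homogeneity, $m\cdot\nabla H_N(m)=pH_N(m)\le Np\beta(E_0+o(1))q^{p/2}$, where $q=|m|^2$. Hence
\[
-\ip{\nabla\T(m)}m\ge\frac q{1-q}\big(P(z(q))-o(1)\big)\ge cq.
\]
Thus $\kappa_N\ge c$ w.h.p., and part (1) follows from Theorem \ref{thm:mixed}.

Now let $\beta>\beta_{\rm BBM}$, and let $q_+$ be the largest solution of $z(q)=z_-$. On $[q_+,1]$,
\[
(1-q)^2\xi''(q)=p(p-1)z(q)^2<p(p-1)z_-z_+=1,
\]
so $q_+\ge q_P$. The function $f(q)=\beta E_0q^{p/2}+V(q)$ has $f'(q)=-P(z(q))/(2(1-q))$, which is positive just to the left of $q_+$. Choose $0<s_1<s_2<\sqrt{q_+}$ and $c>0$ such that $f(s^2)\le f(q_+)-3c$ on $[s_1,s_2]$.

Condition on a fixed point $\sigma^0$ being a critical point of $H_N$ on $S_N$ with $H_N(\sigma^0)=\beta NE$. On the section $\{\ip\sigma{\sigma^0}=s\}$, the Hamiltonian is then $\beta NEs^p$ plus a spherical model with mixture $\xi_{s^2}$. So the section has limiting free energy
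\[
\beta Es^p+\tfrac12\log(1-s^2)+F(\xi_{s^2}).
\]
For $E=E_0$, by \eqref{eq:Ons}, this is at most $f(s^2)$ for $s\ge0$. It equals $f(q_+)$ at $s=\sqrt{q_+}$ and $F(\xi)$ at $s=0$. Let $A_-$, $A_0$ and $A_+$ be the sets on which $\ip\sigma{\sigma^0}$ lies in $[-1,s_1]$, $(s_1,s_2)$ and $[s_2,1]$. By Gaussian concentration, uniformly for $E$ near $E_0$, the bounds
\begin{equation}\label{eq:bottle}
G(A_0)\le e^{-2cN}G(A_+),\qquad\int_{A_-}e^{H_N}d\mu_N\ge e^{N(F(\xi)-c/2)}
\end{equation}
fail with conditional probability at most $e^{-c'N}$, for some $c'>0$.

The exponential rate of the expected number of critical points with $|E-E_0|\le\delta$ tends to zero with $\delta$ \cite{ABC}. In the Kac--Rice formula for this number, the Hessian is a GOE matrix shifted by a point outside its limiting support, because $E_0>E_\infty$. By concentration of linear statistics, the $L^1$ and $L^2$ norms of its determinant have the same exponential rate. So by the Cauchy--Schwarz inequality, for small $\delta$, the expected number of such critical points which violate \eqref{eq:bottle} tends to zero. In particular, w.h.p.\ \eqref{eq:bottle} holds with $\sigma^0$ a global maximizer of $H_N$.

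Since the free energy converges \cite{SubConv} and concentrates, w.h.p.\ $\phi(0)\le N(F(\xi)+c/2)$, and so $G(A_-)\ge e^{-cN}$. Take a test function which is $0$ on $A_-$, is $1$ on $A_+$, and is affine in $\ip\sigma{\sigma^0}$ on $A_0$. It gives
\[
{\rm gap}_N\le\frac{C\,G(A_0)}{N\,G(A_-)G(A_+)}\le e^{-cN}.
\]
This proves part (2).\qed

\end{document}
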